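# Reflections, bendings, and central extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study abstract central extensions of semisimple groups over a real closed field. Sliding two points along their geodesic does not change the product of the reflections in them. In a central extension, this *bending relation* survives up to a commutator of lifts of two elements of a torus. We deduce that the Schur multiplier of a simply connected simple algebraic group is the direct sum of its fundamental group and a divisible group generated by such commutators.

Over $\mathbb R$, the divisible summand is $K_2(\mathbb C)^+$ for every absolutely simple group, including the ten exceptional groups left open by Dupont, Parry, and Sah. It follows that Milnor's isomorphism conjecture holds in degree $2$ for all Lie groups. The conjecture of Berarducci, Peterzil, and Pillay on finite central extensions follows as well.

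## 1. Introduction

Throughout, $k$ is a real closed field, and the reader may take $k=\mathbb R$. Unless stated otherwise, $G$ is the group of $k$-points of a simply connected $k$-simple algebraic group, regarded as an abstract group. It is perfect, and its *Schur multiplier* $H_2(G):=H_2(G,\mathbb Z)$ is the kernel of its universal central extension. We write $\pi_1(G)$ for the fundamental group of the Lie group of the same type. It is finite or infinite cyclic.

There are two visible reasons why a central extension $E\to G$ with kernel $Z$ may fail to split.

- The lifts of two elements of a connected torus need not commute. We call their commutator a *toral symbol*.
- The extension may come from a covering of $G$.

We will show that there is no third reason. The mechanism is taken from Anan'in's study [Ana] of the reflections $R(p)$ in points of the complex hyperbolic plane. The product $R(p_2)R(p_1)$ is unchanged by a *bending*, which slides $p_1,p_2$ together along their geodesic. The main theorem of [Ana] says that bendings connect the decompositions of a generic isometry into three reflections.

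Now lift the reflections to $E$ equivariantly. A bending is a conjugation by an element of a torus containing the product, so it changes the lifted product only by a toral symbol. When these symbols vanish, a lifted product is constant on each class of decompositions connected by bendings. If $p_1,p_2,p_3$ are the midpoints of the sides of a triangle, the lifted product of the three reflections measures the holonomy of a connection around that triangle. Trivial holonomy means that $E$ splits.

Two conjectures motivate the question. Let $L^\delta$ denote a Lie group $L$ with the discrete topology.

**1.1. Conjecture** [Mil]**.** If $L$ has finitely many components and $p$ is prime, then $H_n(BL^\delta,\mathbb Z/p)\to H_n(BL,\mathbb Z/p)$ is an isomorphism.

**1.2. Conjecture** [BPP]**.** Let $L$ be a definably connected group definable in an o-minimal expansion of a real closed field. Then every abstract finite central extension of $L$ is equivalent to a definable one.

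Both conjectures are known for solvable groups, and both reduce to simple groups [Mil], [BaP]. Schur multipliers of split and quasi-split groups are described in [Ste], [Mat], and [Deo]. For Lie groups, the work of Sah and Wagoner [SaW], Sah [Sah], and Dupont, Parry, and Sah [DPS] determines the multiplier of every simple group except
$$F_{4(-52)},\ F_{4(-20)},\ E_{6(-78)},\ E_{6(-26)},\ E_{6(-14)},\ E_{7(-133)},\ E_{7(-25)},\ E_{7(-5)},\ E_{8(-248)},\ E_{8(-24)}.\tag{1.3}$$
As far as we know, these ten cases have remained open, and with them Conjecture 1.2 and the case $n=2$ of Conjecture 1.1.

Our main result is Theorem 5.4. Over any real closed field,
$$H_2(G)\simeq D(G)\oplus\pi_1(G),$$
where $D(G)$ is divisible and generated by toral symbols. The proof uses no previously computed multiplier. For $k=\mathbb R$ and absolutely simple $G$, Theorem 6.2 identifies $D(G)$ with the part $K_2(\mathbb C)^+$ of $K_2(\mathbb C)$ fixed by complex conjugation; this step does use [DPS]. Conjecture 1.1 for $n=2$ and Conjecture 1.2 follow (Corollaries 6.3 and 6.4). We prove nothing about $n\ge3$.

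Several ingredients are older. Over $\mathbb R$, Proposition 3.1 is attributed to Mather (see [AlD], [Sah]). Orthogonal projections and Gerling's dissection by the incentre are standard in the theory of scissors congruences [Dup]. Lemma 2.5 goes back to Steinberg, and the reduction of compact groups to rank two goes back to Borovoi [Bor].

## 2. Lifts and connections

In this section, we fix conventions and express the splitting of an extension in terms of holonomy.

Topological words are meant in the semialgebraic sense. Every semisimple $k$-group has a model over the real algebraic numbers. The facts we use about such groups, their subgroups, and their symmetric spaces are standard over $\mathbb R$ [Hel]. They are of first order, since the number of factors in each statement about generation is bounded. So they hold over $k$ by Tarski's principle. This principle is never applied to the extension $E$.

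Put $U:=\{u\in k(i)\mid u\bar u=1\}$. A *connected torus* is the identity component of the group of $k$-points of a $k$-torus. It is a product of copies of $U$ and $k_{>0}$, hence divisible.

Let $1\to Z\to E\to G\to1$ be a central extension. The group $G$ acts on $E$ by conjugation, $e\mapsto{}^ge$. For commuting $g,h\in G$, the *symbol* $c(g,h)\in Z$ is the commutator of any preimages of $g$ and $h$. It is bimultiplicative and invariant under conjugation. The toral symbols of a connected torus therefore generate a divisible group. A *lift* of a homomorphism $H\to G$, in particular of a subgroup, is a homomorphism $\sigma:H\to E$ covering it.

**2.1. Remark.**

- *Two lifts of $H$ differ by a character $H\to Z$. So a perfect subgroup has at most one lift, and this lift is equivariant under the normalizer.*
- *If $g$ centralizes a perfect subgroup $H$, then $c(g,H)=1$.*
- *If $H_1$ is perfect, lifts of $H_1$ and $H_2$ combine into a lift of $H_1\rtimes H_2$.*
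- *A character $\chi$ of a divisible group with $\chi(t^{-1})=\chi(t)$ for all $t$ is trivial* ■

**2.2. Definition.** The extension $E$ is *admissible over* a semialgebraic subgroup $H$ if the preimage of every connected torus in $H$ is abelian. It is *admissible* if it is admissible over $G$. Admissibility passes to subgroups and to pullbacks along algebraic homomorphisms.

The next lemma is the lifted bending relation.

**2.3. Lemma.** *Let $B$ be a connected torus with abelian preimage, and let $\widetilde w\in E$ lie over an element $w$ such that $wbw^{-1}=b^{-1}$ for all $b\in B$. Then*
$$ {}^{bb_2}\widetilde w\,({}^{bb_1}\widetilde w)^{-1}={}^{b_2}\widetilde w\,({}^{b_1}\widetilde w)^{-1}\qquad\text{for all }b,b_1,b_2\in B.$$

**Proof.** The right-hand side lies over $b_2^2b_1^{-2}\in B$, and the left-hand side is its conjugate by $b$ ■

Let $G$ act transitively on a set $X$ with stabilizers $K_x$, and let $\sigma_o$ be a lift of $K_o$. Conjugating $\sigma_o$, we get a well-defined lift $\sigma_x$ of each $K_x$. Put $Y:=E/\sigma_o(K_o)$. The group $Z$ acts simply transitively on each fibre $Y_x$ of $Y\to X$, and $\sigma_x(K_x)$ fixes $Y_x$ pointwise.

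A *connection* is an $E$-invariant family of $Z$-equivariant bijections $\tau_{yx}:Y_x\to Y_y$ with $\tau_{xx}=1$ and $\tau_{xy}=\tau_{yx}^{-1}$. Its *holonomy* is
$$h(x,y,z):=\tau_{xz}\tau_{zy}\tau_{yx}\in Z.$$
The holonomy is $G$-invariant, is inverted by odd permutations of the vertices, and satisfies
$$h(x,y,z)=h(u,x,y)\,h(u,y,z)\,h(u,z,x).\tag{$*$}$$

**2.4. Lemma.** *If some connection has trivial holonomy, then $\sigma_o$ extends to a lift of $G$.*

**Proof.** Every point of $Y$ lies on a unique section $s$ with $s(y)=\tau_{yx}s(x)$ for all $x,y$. The group $E$ permutes these sections, and $Z$ does so simply transitively. The stabilizer of one section is a complement to $Z$ that contains $\sigma_o(K_o)$ ■

**2.5. Lemma.** *Let $t\in G$ normalize a unipotent algebraic subgroup $N$ and act diagonalizably on its Lie algebra, with integer eigenvalues greater than $1$. Then $N$ has a unique $t$-equivariant lift. This lift is equivariant under every element that normalizes $N$ and commutes with $t$.*

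**Proof.** The group $N$ is generated by one-parameter subgroups on which $tnt^{-1}=n^b$ for an integer $b>1$. These subgroups are divisible, so every $t$-invariant character of $N$ is trivial. This gives uniqueness and hence the last assertion.

Let $V$ be the central subgroup of $N$ corresponding to the largest eigenvalue $a$. For $v\in V$ and $n$ as above, $c(v,n)=c(v^a,n^b)=c(v,n)^{ab}$. As $V$ is divisible, $c(V,N)=1$. The map $\widetilde v\mapsto{}^t\widetilde v\,\widetilde v^{-1}$ is thus a homomorphism on the preimage of $V$. It kills $Z$ and covers the bijection $v\mapsto v^{a-1}$. Its image is a $t$-stable lift of $V$, central in the preimage of $N$. We factor it out and proceed by induction on the number of eigenvalues ■

## 3. Bendings in the sphere and in the hyperbolic plane

In this section, we treat the two groups of type $A_1$. Two reflections suffice for the first, and three are needed for the second.

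**3.1. Proposition.** *Every admissible extension of $\mathrm{SU}(2)$ splits.*

**Proof.** We view $\mathrm{SU}(2)$ as the group of unit quaternions. A point $p$ of the sphere of unit imaginary quaternions acts on this sphere as the reflection in $p$. The centralizer of $p$ is a connected torus containing $p$. So we can choose preimages $\widetilde p\in E$ such that ${}^g\widetilde p$ is the preimage chosen for $gpg^{-1}$.

The decompositions $g=pq^{-1}$ into points of the sphere correspond to the points $q$ orthogonal to the imaginary part of $g$. If $g\ne\pm1$, these $q$ form a great circle, and the connected torus containing $g$ permutes them transitively. Hence any two decompositions differ by a bending, and
$$\sigma(g):=\widetilde p\,\widetilde q^{\,-1}$$
does not depend on the decomposition. The same holds for $g=\pm1$, because all decompositions are conjugate and $c(g,\mathrm{SU}(2))=1$.

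Given $g$ and $g'$, choose $q$ orthogonal to both imaginary parts. Then $g=pq^{-1}$ and $g'=qr^{-1}$ for suitable $p,r$. Therefore $\sigma(g)\sigma(g')=\widetilde p\,\widetilde r^{\,-1}=\sigma(gg')$ ■

The following proof contains a planar counterpart of [Ana, Theorem 4.2.2].

**3.2. Proposition.** *For every admissible extension $E$ of $\mathrm{SL}_2(k)$, there exists $a\in Z$ such that $E/\langle a\rangle$ splits.*

**Proof.** Let $X$ be the hyperbolic plane. Each stabilizer $K_p$ is a connected torus. Choose equivariantly the half-turns $R(p)\in K_p$ and their preimages $\widetilde R(p)\in E$. By Lemma 2.3, the product $\widetilde R(p_2)\widetilde R(p_1)^{-1}$ is unchanged by bendings of $p_1,p_2$. If $p$ is the midpoint between $x$ and $y$, put
$$t_{yx}:=\widetilde R(p)\widetilde R(x)^{-1}=\widetilde R(y)\widetilde R(p)^{-1}.$$
Then $t_{xy}=t_{yx}^{-1}$.

Let $p_1,p_2,p_3$ be the midpoints of the sides $xy,yz,zx$ of a triangle $\Delta$, and put
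$$H(\Delta):=t_{xz}t_{zy}t_{yx}=\widetilde R(x)\widetilde R(p_3)^{-1}\widetilde R(p_2)\widetilde R(p_1)^{-1}.$$
This element lies over $K_x$. Conjugation identifies all the $K_x$ with $U$, and all their preimages with one abelian group $\widehat U$. Being a holonomy with values in $\widehat U$, the function $H$ is invariant, alternating, and satisfies $(*)$. It is trivial on collinear triples, since in that case the pairs $p_1,p_2$ and $x,p_3$ differ by a bending.

The image $F(\Delta)\in U$ of $H(\Delta)$ acts on $X$ as the rotation through the area of $\Delta$. For positively oriented triangles, its values fill an open quarter $I$ of the circle $U$ with one end at $1$.

We claim that, for such triangles, $H(\Delta)$ depends only on $F(\Delta)$. Bending $p_1,p_2$ moves $y$ and keeps $x$, $z$, and $H(\Delta)$ fixed. It gives the side $xy$ any sufficiently large length. So two triangles with the same $F$ may be assumed to share $x$ and $y$, hence also $p_1$. The transvection $R(p_3)^{-1}R(p_2)$ is then the same for both. The two pairs $p_2,p_3$ lie on its axis and differ by a bending, which proves the claim.

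Write $H=\varphi(F)$ with $\varphi:I\to\widehat U$. Suppose that $u,v,uv\in I$. A segment from a vertex cuts a triangle with $F=uv$ into triangles with $F=u$ and $F=v$. Hence $\varphi(uv)=\varphi(u)\varphi(v)$.

Let $\widetilde U$ be the ordered divisible group of angles, an extension of $U$ by the infinite cyclic group of full turns. We order it so that $I$ consists of positive angles. Every positive $\theta\in\widetilde U$ satisfies $\theta/n\in I$ for large $n$, and the rule $\varphi(\theta):=\varphi(\theta/n)^n$ extends $\varphi$ to a homomorphism $\widetilde U\to\widehat U$. Let $a\in Z$ be the image of a full turn. In $E/\langle a\rangle$, the map $\varphi$ becomes a lift $\sigma_o$ of $K_o$, and $H=\sigma_o(F)$ for all triangles. So the $t_{yx}$ define a connection with trivial holonomy, and Lemma 2.4 applies ■

## 4. Reflections and triangles

In this section, $(G,X)$ is one of the following pairs.

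- $G$ has $k$-rank one and $X$ is its symmetric space, a real, complex, quaternionic, or octonionic hyperbolic space.
- $G$ is $\mathrm{SU}(3)$, $\mathrm{Spin}(5)$, or the compact $G_2$. Respectively, $X$ is the complex projective plane, the sphere $S^4$, or the sphere $S^6$ of unit imaginary octonions.

The extension $E$ is admissible and $\sigma_o$ is a lift of $K_o$. We use the notation of Section 2.

For a geodesic $\Gamma$, let $M_\Gamma$ be its pointwise stabilizer. There is a connected torus $B_\Gamma$ that centralizes $M_\Gamma$ and is transitive on $\Gamma$. For $G_2$, it is a circle in the centralizer of $M_\Gamma\simeq\mathrm{SU}(2)$. In the other cases it consists of transvections. A *reflection of $\Gamma$ in* $p\in\Gamma$ is an element of $K_p$ that preserves $\Gamma$ and reverses its direction. Such elements exist and are unique modulo $M_\Gamma$.

**4.1. Lemma.** *The restriction of $\sigma_x$ to $M_\Gamma$ does not depend on $x\in\Gamma$. Hence, if a reflection $w$ of $\Gamma$ in $p$ sends $x\in\Gamma$ to $y$, the bijection $\sigma_p(w):Y_x\to Y_y$ does not depend on the choice of $w$.*

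**Proof.** We need $c(B_\Gamma,M_\Gamma)=1$. Since $M_\Gamma$ is compact, a power $m^j$ of any $m\in M_\Gamma$ lies in a connected torus $T\le M_\Gamma$. The product $B_\Gamma T$ is a connected torus. So $c(b^j,m)=c(b,m^j)=1$ for all $b\in B_\Gamma$, and $B_\Gamma$ is divisible ■

A *plane* is a totally geodesic surface $P\subset X$ together with a homomorphism $S\to G$, where $S$ is $\mathrm{SU}(2)$ or $\mathrm{SL}_2(k)$ and acts on $P$ as the identity component of its isometry group. The plane is *matched* if $S$ has a lift $\sigma_S$ that agrees with $\sigma_x$ on the stabilizer $S_x$ for some, hence for every, $x\in P$.

**4.2. Remark.** *Let $P$ be matched, $x\in P$, and $g\in S$. Then $\sigma_S(g):Y_x\to Y_{gx}$ depends only on $x$ and $gx$. Taking half-turns for $g$, we see that these maps coincide with the bijections of Lemma 4.1 for all geodesics in $P$. In particular, those bijections have trivial holonomy on $P$* ■

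**4.3. Proposition.** *Every admissible extension of $\mathrm{SU}(3)$, $\mathrm{Spin}(5)$, or the compact $G_2$ splits.*

**Proof.** We will find a lift $\sigma_o$ and a $G$-invariant family of matched planes with the following properties.

(a) Every geodesic lies in a plane of the family. By Remark 4.2, the bijection of Lemma 4.1 is then independent of $p$.

(b) This bijection is also independent of the geodesic through $x\ne y$.

(c) For any $x,y,z$, there is a point $u$ such that each of the triples $(u,x,y)$, $(u,y,z)$, $(u,z,x)$ lies in a plane of the family.

By (a) and (b), we get a connection. Its holonomy is trivial by (c), Remark 4.2, and $(*)$. Lemma 2.4 then applies. By Proposition 3.1, the group $S$ of each plane has a unique lift $\sigma_S$.

$\bullet$ Let $G=\mathrm{SU}(3)$. The family consists of the complex lines and the real projective planes. If $S$ is the group of a complex line through $o$, then $K_o=\mathrm{SU}(2)\rtimes S_o$. We define $\sigma_o$ by the unique lift of the first factor and by $\sigma_S$ on the second. All complex lines are now matched. This gives (a) and (b), since every geodesic through $x\ne y$ lies in the complex line joining them.

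Let $P$ be a real plane and let $x\in P$. The group $S_x$ is the normalizer of a circle. Its character $\sigma_S\sigma_x^{-1}$ is trivial on this circle by Remark 2.1. The other component of $S_x$ contains a half-turn $w$ about a point $x'\in P$ orthogonal to $x$. As $w$ lies in the identity component of $S_{x'}$, we have $\sigma_S(w)=\sigma_{x'}(w)$.

It remains to see that $\sigma_x=\sigma_{x'}$ on the maximal torus $K_x\cap K_{x'}$. This torus is generated by $S'_x=S'_{x'}$ and $M_\Gamma$, where $S'$ is the group of the complex line and $\Gamma$ is a geodesic through $x,x'$. The two lifts agree on $S'_x$ because the line is matched, and on $M_\Gamma$ by Lemma 4.1. So $P$ is matched.

For (c), take a complex line containing $x,y$, and let $u$ be the orthogonal projection of $z$ to it. If $z$ is the polar point, take any $u$ in the line. The triples $(u,y,z)$ and $(u,z,x)$ lie in real planes.

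$\bullet$ Let $X$ be a sphere. Then $K_o$ is $\mathrm{SU}(2)\times\mathrm{SU}(2)$ or $\mathrm{SU}(3)$, and it has a unique lift by what we have proved. In particular, $\sigma_{-x}=\sigma_x$. Since $K_x$ is transitive on the geodesics through $x$ and $-x$, we obtain (b).

Every plane is matched. Indeed, an element of $S$ that sends $x$ to $-x$ inverts the circle $S_x$, and both $\sigma_S$ and $\sigma_x$ are equivariant under it. So the character $\sigma_S\sigma_x^{-1}$ is trivial by Remark 2.1.

For $S^4$, every great $2$-sphere is a plane, and (a) and (c) are clear.

For $S^6$, we use two kinds of great $2$-spheres. Those of the first kind are the unit spheres in the imaginary parts of quaternion subalgebras. Those of the second kind are spanned by orthonormal $e_1,e_2,e_3$ with $e_3\perp e_1e_2$. They are planes because $G_2$ is simply transitive on such triples, and every orthonormal basis of the span is such a triple. Property (a) is clear.

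For (c), take a quaternion subalgebra $Q$ containing $x,y$. Write $z=ru+z'$ with $r\in k$, $u\in Q\cap X$, and $z'\perp Q$. The triple $(u,x,y)$ lies in a plane of the first kind. Each of the other two triples lies in a plane of the second kind ■

**4.4. Proposition.** *Let $G$ have $k$-rank one. If $G\simeq\mathrm{SU}(n,1)$, assume one of the following:*

*(i) the complex lines of $X$ are matched;*

*(ii) $n=1$, and some automorphism of $E$ is trivial on $Z$, preserves $\sigma_o(K_o)$, and induces an orientation-reversing isometry of $X$.*

*Then $\sigma_o$ extends to a lift of $G$.*

**Proof.** For $x\ne y$, let $\tau_{yx}$ be the bijection of Lemma 4.1 with $p$ the midpoint. This is a connection.

Its holonomy is trivial on collinear triples. Indeed, let $x,y,z\in\Gamma$, and let $p_1,p_2,p_3$ be the midpoints of $xy,yz,zx$. Take a reflection $w$ of $\Gamma$ in $x$. It inverts $B_\Gamma$. Put $\widetilde R(bx):={}^b\sigma_x(w)$ for $b\in B_\Gamma$. By Lemma 2.3,
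$$\widetilde R(p_2)\widetilde R(p_1)^{-1}=\widetilde R(p_3)\widetilde R(x)^{-1}.$$
On $Y_x$, this reads $\tau_{zy}\tau_{yx}=\tau_{zx}$.

Call a plane *reversible* if the restriction of $h$ to it is invariant under all of its isometries. The holonomy is trivial on such a plane. Indeed, let $u$ be the incentre of a triangle $x_1x_2x_3$, and let $y_j$ be the foot of the perpendicular from $u$ to $x_jx_{j+1}$, with indices modulo $3$. By $(*)$ and the collinear case,
$$h(x_1,x_2,x_3)=\prod_jh(u,x_j,y_j)\,h(u,y_{j-1},x_j).$$
The reflection of the plane in the line $ux_j$ interchanges $y_j$ and $y_{j-1}$. So $h(u,x_j,y_j)=h(u,x_j,y_{j-1})=h(u,y_{j-1},x_j)^{-1}$, and the product is $1$.

If $X$ is real hyperbolic of dimension at least $3$, every triangle lies in a plane, and $G$ induces all isometries of this plane. So we are done in this case.

Otherwise, let $L$ be the complex, quaternionic, or octonionic line through $x\ne y$, and let $u$ be the point of $L$ nearest to $z$. Unless they are collinear, the triples $(u,y,z)$ and $(u,z,x)$ lie in totally real planes. Such a plane is reversible, since its stabilizer in a suitable subgroup $\mathrm{SU}(2,1)\le G$ contains the disconnected group $\mathrm{SO}(2,1)$.

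It remains to consider the triple $(u,x,y)$ in $L$. If $L$ is quaternionic or octonionic, it is a real hyperbolic space of dimension $4$ or $8$, and $G$ induces all its orientation-preserving isometries. The planes in $L$ are then reversible. If $L$ is complex, it is matched in case (i) and reversible in case (ii). Hence $h$ is trivial by $(*)$, and Lemma 2.4 applies ■

## 5. Simple groups

In this section, we reduce an arbitrary $G$ to the groups of Sections 3 and 4.

**5.1. Proposition.** *Every admissible extension of a compact simply connected semisimple group splits.*

**Proof.** By Remark 2.1, we may assume that $G$ is simple. By Propositions 3.1 and 4.3, we may assume that its rank is at least $3$.

Let $T$ be a maximal torus. It is the direct product of the circles $\alpha^\vee(U)$ over the simple roots $\alpha$. For a set $J$ of at most two simple roots, consider the Levi subgroup
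$$L_J=G_J\rtimes\prod_{\alpha\notin J}\alpha^\vee(U).$$
Here $G_J$ is simply connected and semisimple of rank $|J|$, so it has a unique lift. These lifts agree under inclusions. The resulting lifts of the circles $\alpha^\vee(U)$ commute and give a lift of $T$. By Remark 2.1, we obtain lifts $\sigma$ of all the $L_J$, compatible with inclusions.

The set $X=G/T$ is the set of chambers of the building of $G$ over $k(i)$, and $L_J$ is the stabilizer of the standard residue of type $J$. Put $Y:=E/\sigma(T)$. For $g\in E$ and $l\in L_{\{\alpha\}}$, the rule $g\,\sigma(T)\mapsto g\,\sigma(l)\sigma(T)$ defines an $E$-invariant transport between the fibres over adjacent chambers. The transport is trivial along every closed gallery inside a residue of rank at most $2$.

By Tits's theorem [Ron, Theorem 4.3], every closed gallery in a building can be contracted by moves inside such residues. So the transport along galleries is a connection with trivial holonomy, and Lemma 2.4 applies ■

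**5.2. Noncompact groups.** Let $G$ be noncompact, with an Iwasawa decomposition $G=KAN$. For a simple restricted root $\alpha$, let $G_\alpha$ be the subgroup generated by the root groups of $\pm\alpha$. We recall the following facts [Hel].

- The group $K$ is connected and $\pi_1(K)=\pi_1(G)$.
- The groups $G_\alpha$ are simply connected, $k$-simple, and of $k$-rank one, and they generate $G$. Intersecting with $K,A,N$ gives Iwasawa decompositions $G_\alpha=K_\alpha A_\alpha N_\alpha$, and $A$ is the direct product of the $A_\alpha$.
- The group $K$ is semisimple unless $G$ is *hermitian*. The latter happens exactly when the restricted root system has type $C_r$ or $BC_r$, $r\ge1$, and its longest roots have multiplicity one.
- If $G$ is hermitian, exactly one simple root $\alpha_0$ is a longest root or half of one, and $G_{\alpha_0}\simeq\mathrm{SU}(n,1)$. Let $S\simeq\mathrm{SL}_2(k)$ be the subgroup of $G_{\alpha_0}$ corresponding to a complex line through the point fixed by $K_{\alpha_0}$. Then $K=K'\rtimes(S\cap K)$, where $K'$ is simply connected and semisimple, possibly trivial.
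- For every other simple root with $G_\alpha\simeq\mathrm{SU}(n,1)$, we have $n=1$, and the Cartan integer $\langle\alpha,\beta^\vee\rangle$ is odd for some restricted root $\beta$.

**5.3. Proposition.** *Let $E$ be admissible over $A$ and over every $G_\alpha$, and let $\sigma$ be a lift of $K$. If $G$ is hermitian, assume that $\sigma$ agrees on $S\cap K$ with a lift of $S$. Then $E$ splits.*

**Proof.** By Proposition 4.4, $\sigma|_{K_\alpha}$ extends to a lift $\sigma_\alpha$ of $G_\alpha$. Indeed, condition (i) holds for $\alpha_0$. For the other roots with $G_\alpha\simeq\mathrm{SL}_2(k)$, take $\beta$ as in 5.2. The element $\beta^\vee(-1)$ lies in $K$ and acts on $G_\alpha$ as conjugation by $\mathrm{diag}(1,-1)$, so it provides condition (ii).

The groups $\sigma_\alpha(A_\alpha)$ commute, and they define a lift $\sigma_A$ of $A$. Apply Lemma 2.5 to the value at $2$ of a regular dominant cocharacter. We get an $A$-equivariant lift $\sigma_N$ of $N$, which agrees with $\sigma_\alpha$ on $N_\alpha$ by uniqueness. Thus $B:=\sigma_A(A)\sigma_N(N)$ is a lift of $AN$.

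Fix $\alpha$. Let $A^\alpha$ be the kernel of $\alpha$ in $A$, and let $N^\alpha$ be the unipotent radical of the standard parabolic subgroup attached to $\alpha$. The perfect group $G_\alpha$ centralizes $A^\alpha$, so it centralizes $\sigma_A(A^\alpha)$. It normalizes $\sigma_N(N^\alpha)$ by Lemma 2.5 applied to a suitable $t\in A^\alpha$. Hence it normalizes the group $B^\alpha:=\sigma_A(A^\alpha)\sigma_N(N^\alpha)$. Since $B=B^\alpha\sigma_\alpha(A_\alpha N_\alpha)$, we obtain
$$B\,\sigma_\alpha(G_\alpha)=B^\alpha\sigma_\alpha(G_\alpha)=\sigma_\alpha(G_\alpha)B^\alpha=\sigma(K_\alpha)B.$$

So the set $\sigma(K)B$ is stable under right multiplication by every $\sigma_\alpha(G_\alpha)$, and it contains the group they generate. This group maps onto $G$. It does so injectively, because $\sigma(K)B$ maps bijectively onto $KAN$ ■

Let $D(G)\le H_2(G)$ be the subgroup generated by the toral symbols, in the universal central extension, of the connected tori that lie in $K$, in $A$, or in some $G_\alpha$. For compact $G$, we take $K=G$.

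**5.4. Theorem.** *Let $k$ be real closed, and let $G$ be the group of $k$-points of a simply connected $k$-simple algebraic group. Then $D(G)$ is the maximal divisible subgroup of $H_2(G)$, and*
$$H_2(G)\simeq D(G)\oplus\pi_1(G).$$
*Every central extension of $G$ with finite kernel is a pushout of a finite connected semialgebraic covering of $G$.*

**Proof.** The group $D(G)$ is divisible, hence a direct summand. Let $E$ be the universal central extension modulo $D(G)$, with kernel $Z:=H_2(G)/D(G)$. It is admissible over $K$, $A$, and the $G_\alpha$. Since $E$ is perfect, a quotient $E/Z'$ with $Z'\le Z$ splits only if $Z'=Z$.

If $G$ is compact, then $Z=1$ by Proposition 5.1.

Suppose that $G$ is noncompact and not hermitian. By Proposition 5.1, the simply connected cover of $K$ has a lift. This lift maps $\pi_1(K)$ onto some $Z'\le Z$, and $K$ lifts to $E/Z'$. By Proposition 5.3, $Z'=Z$. So $Z$ is a quotient of the finite group $\pi_1(G)$.

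Suppose that $G$ is hermitian. By Proposition 3.2, the group $S$ lifts to $E/\langle a\rangle$ for some $a\in Z$. So does $K'$, by Proposition 5.1. These lifts combine into a lift of $K=K'\rtimes(S\cap K)$. By Proposition 5.3, $Z=\langle a\rangle$.

Conversely, every finite quotient of $\pi_1(G)$ is the kernel of a finite connected covering of the corresponding Lie group. This covering is semialgebraic over the real algebraic numbers (see [HPP]), and its elements are products of boundedly many commutators. It therefore gives a perfect semialgebraic central extension of $G$ over $k$. Its kernel is a finite quotient of $H_2(G)$, hence of $Z$.

It follows that $Z\simeq\pi_1(G)$ in all cases, and that the coverings realize all finite quotients of $Z$. Since $Z$ has no nontrivial divisible subgroup, $D(G)$ is the maximal divisible subgroup. Finally, a central extension with finite kernel is classified by a homomorphism from $H_2(G)$ to that kernel, and this homomorphism factors through a finite quotient of $Z$ ■

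## 6. Schur multipliers and the two conjectures

In this section, we identify $D(G)$ for $k=\mathbb R$ and deduce the conjectures.

We recall three facts. First, the multiplier of a simply connected simple complex group is $K_2(\mathbb C)$. For cocharacters $\lambda,\mu$ of a maximal torus, $c(\lambda(x),\mu(y))=\{x,y\}^{(\lambda,\mu)}$, where $(\,,)$ is the normalized Weyl-invariant form [Mat]. So a nontrivial homomorphism between such groups induces multiplication by a positive integer on $K_2(\mathbb C)$.

Second, $K_2(\mathbb C)$ is uniquely divisible [BaT]. By the transfer to $K_2(\mathbb R)$, the subgroup $K_2(\mathbb C)^+$ is generated by the symbols $\{r,s\}$ with $r,s>0$.

Third, the result of [DPS] says that, for absolutely simple $G$ outside the list (1.3), complexification maps the multiplier of the universal covering group of $G$ isomorphically onto $K_2(\mathbb C)^+$. This multiplier is the kernel of the surjection $H_2(G)\to\pi_1(G)$, so it equals $D(G)$ by Theorem 5.4.

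**6.1. Lemma.** *Let $T\le G$ be either $A$ or a maximal torus of a compact simple subgroup. Then the toral symbols of $T$ are generated by those of the subtorus given by any one nontrivial cocharacter.*

**Proof.** Write $T=\Lambda\otimes V$, where $\Lambda$ is the cocharacter lattice and $V$ is $\mathbb R_{>0}$ or $U$. The symbol factors through the Weyl group coinvariants of $T\otimes T=(\Lambda\otimes\Lambda)\otimes(V\otimes V)$. Here $V\otimes V$ is a $\mathbb Q$-vector space. The Weyl group is absolutely irreducible on $\Lambda_{\mathbb Q}$, so the coinvariants of $\Lambda_{\mathbb Q}\otimes\Lambda_{\mathbb Q}$ are spanned by $\lambda\otimes\lambda$ for any $\lambda\ne0$ ■

**6.2. Theorem.** *Let $k=\mathbb R$ and let $G$ be absolutely simple. Then complexification maps $D(G)$ isomorphically onto $K_2(\mathbb C)^+$. Thus*
$$H_2(G)\simeq K_2(\mathbb C)^+\oplus\pi_1(G),$$
*and the Schur multiplier of the universal covering group of $G$ is $K_2(\mathbb C)^+$.*

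**Proof.** We may assume that $G$ is in the list (1.3). For a nontrivial homomorphism $H\to G$ with $H$ classical, simply connected, and absolutely simple, let $D_H$ be the image of $D(H)$ in $H_2(G)$. By the recalled facts, $D_H$ maps isomorphically onto $K_2(\mathbb C)^+$. It therefore suffices to find $H$ with $D_H=D(G)$.

If $G$ is compact, a root subgroup $\mathrm{SU}(2)$ works by Lemma 6.1. If $G=F_{4(-20)}$, the subgroup $\mathrm{Spin}(8,1)$ works, because it contains a conjugate of each of the two types of maximal tori.

For the remaining five groups, the data are as follows. Here $K$ is given up to a finite covering as $K_1\times K_2$.

| $G$ | $K_1$ | $K_2$ | the groups $G_\alpha$ |
|---|---|---|---|
| $E_{6(-26)}$ | $F_4$ | $1$ | $\mathrm{Spin}(9,1)$ |
| $E_{6(-14)}$ | $\mathrm{Spin}(10)$ | $U$ | $\mathrm{Spin}(7,1)$, $\mathrm{SU}(5,1)$ |
| $E_{7(-25)}$ | $E_6$ | $U$ | $\mathrm{Spin}(9,1)$, $\mathrm{SL}_2(\mathbb R)$ |
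| $E_{7(-5)}$ | $\mathrm{Spin}(12)$ | $\mathrm{SU}(2)$ | $\mathrm{Spin}(5,1)$, $\mathrm{SL}_2(\mathbb R)$ |
| $E_{8(-24)}$ | $E_7$ | $\mathrm{SU}(2)$ | $\mathrm{Spin}(9,1)$, $\mathrm{SL}_2(\mathbb R)$ |

The toral symbols of $A_\alpha$ lie in $D_{G_\alpha}$, and their images generate $K_2(\mathbb C)^+$. So they generate $D_{G_\alpha}$. By Lemma 6.1, all the $D_{G_\alpha}$ coincide with one group $D_0$, generated by the toral symbols of $A$. It remains to show that $D_0$ contains the toral symbols of $K$.

Some $K_\alpha$ has a simple factor of rank at least $2$, and this factor lies in $K_1$. By Lemma 6.1, the toral symbols of $K_1$ lie in $D_0$. The symbols between $K_1$ and $K_2$ vanish, because $K_1$ is perfect.

Suppose that $K_2\ne1$. The $K_\alpha$ generate $K$: if they generate $K^*$, then $K^*AN$ is stable under right multiplication by every $G_\alpha$, so it equals $G$. Hence some $K_\alpha$ contains a circle $u\mapsto\lambda_1(u)\lambda_2(u)$ with $\lambda_j(u)\in K_j$ and $\lambda_2$ nontrivial. The symbols of this circle lie in $D_0$ and equal
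$$c(\lambda_1(u),\lambda_1(v))\,c(\lambda_2(u),\lambda_2(v)).$$
So $D_0$ contains the symbols of $\lambda_2(U)$, which is a maximal torus of $K_2$. Thus $D_0=D(G)$ ■

**6.3. Corollary.** *Conjecture 1.1 holds for $n\le2$.*

**Proof.** Let $F_L$ be the homotopy fibre of $BL^\delta\to BL$. Up to homotopy, it depends only on the Lie algebra of $L$, and it is acyclic modulo $p$ when this algebra is solvable [Mil]. By the Serre spectral sequence, it suffices to show that $H_n(F_L,\mathbb Z/p)=0$ for $n=1,2$.

We may take $L$ connected and simply connected. If $L'$ is its radical, there is a fibration $F_{L'}\to F_L\to F_{L/L'}$. Together with the Künneth formula, this reduces us to simple $L$. Then $BL$ is $3$-connected, so $H_n(F_L,\mathbb Z/p)=H_n(BL^\delta,\mathbb Z/p)$ for $n\le2$.

Now $L$ is the universal covering group of some $G$. It is perfect, and its multiplier is the kernel of $H_2(G)\to\pi_1(G)$. By Theorem 5.4, this kernel is the divisible group $D(G)$. Both homology groups modulo $p$ therefore vanish ■

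**6.4. Corollary.** *Conjecture 1.2 holds.*

**Proof.** Baro and Palacín [BaP] proved that it suffices to consider definably simple $L$. By [PPS], such an $L$ is definably isomorphic to the identity component of the group of $k$-points of a $k$-simple adjoint group, where $k$ is a definable real closed field. Thus $L$ is the quotient of some $G$ by its finite centre.

Let $E\to L$ be a central extension with finite kernel $Z$. Apply Theorem 5.4 to its pullback to $G$. We get a finite semialgebraic covering $\widehat G\to G$ and a homomorphism $\varphi:\widehat G\to E$ over $L$. Then $E$ is equivalent to the quotient of $\widehat G\times Z$ by the finite subgroup
$$\{(g,\varphi(g)^{-1})\mid g\in\ker(\widehat G\to L)\}.$$
This quotient is definable ■
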